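\documentclass[reqno]{amsart}
\usepackage{amsfonts, amsmath, amssymb}
\usepackage[margin = 1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dVol}{dVol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}

\title{A polynomial spectral gap for the Riemann moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Weil--Petersson metric makes the moduli space $\M_{g,n}$ an incomplete orbifold of finite volume with crossing cusp edges. We prove that the first nonzero eigenvalue of its Laplacian and its Cheeger constant are at least $(g+n)^{-C}$, where $C$ is a universal constant. We also show that its heat kernel is uniformly close to equilibrium after time $(g+n)^C$. A polynomial loss cannot be avoided in general, since the first eigenvalue of $\M_{0,n}$ is $O(n^{-1/2})$. The proof uses a barrier obtained from a complex Monge--Amp\`ere equation on the Deligne--Mumford compactification and estimated along Teichm\"uller discs.
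\end{abstract}

\maketitle

\section{Introduction}

The moduli space $\M=\M_{g,n}$ of finite-area hyperbolic surfaces of genus $g$ with $n$ labelled cusps is a complex orbifold of dimension $N=3g-3+n$, which we assume to be positive. Its Weil--Petersson metric is K\"ahler and has finite volume. Near a point of the Deligne--Mumford compactification $\Mb$ at which $k$ boundary divisors meet, the metric is quasi-isometric to
\begin{equation}\label{eq:model}
\sum_{j=1}^k \big(dx_j^2+x_j^6\,d\theta_j^2\big)+|ds|^2,\qquad s\in\mathbb C^{N-k},
\end{equation}
where $x_j^2$ is comparable to the length of the $j$th pinching geodesic. Each divisor is therefore an incomplete cusp edge of the kind studied by Gell-Redman and Swoboda \cite{GS}, and as many as $N$ of them cross at one point.

Our subject is the Laplacian $\Delta=-\operatorname{div}\operatorname{grad}$ on functions on $\M$, and the dependence of its spectrum on $g$ and $n$. We let $\mu$ be the Weil--Petersson volume normalized to have total mass one, and we take the Friedrichs extension of $\Delta$ from $C_c^\infty(\M)$ in $L^2(\mu)$. Its spectrum is discrete, and we denote it by $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$. Throughout the paper
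\[
\sigma:=g+n\ge2,
\]
and $C,c$ denote positive \emph{universal} constants, which may change from line to line but never depend on $g$ or $n$. The main result is the following.

\begin{theorem}\label{thm:gap}
For every $g$ and $n$,
\begin{equation}\label{eq:gap}
\lambda_1(\M_{g,n})\ge (g+n)^{-C}.
\end{equation}
More precisely, every locally Lipschitz function $f$ on $\M$ with $f,|\nabla f|\in L^2(\mu)$ satisfies
\begin{equation}\label{eq:poincare}
\int_\M\Big(f-\int_\M f\,d\mu\Big)^2d\mu\le \sigma^{C}\int_\M|\nabla f|^2\,d\mu .
\end{equation}
\end{theorem}

The higher eigenvalues obey a bound with the same uniformity, namely
\begin{equation}\label{eq:higher}
\lambda_j(\M_{g,n})\ge \sigma^{-C}\,j^{\,c/N}\qquad\text{for all } j\ge1 .
\end{equation}
This is proved in \S\ref{sec:heat}.

The geometric counterpart of a spectral gap is an isoperimetric inequality. In \S\ref{sec:iso} we show that moduli space has no bottleneck of less than inverse polynomial size.

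\begin{theorem}\label{thm:cheeger}
Every open set $E\subset\M_{g,n}$ with smooth boundary satisfies
\[
\Area(\p E)\ge (g+n)^{-C}\min\{\Vol(E),\ \Vol(\M\setminus E)\}.
\]
\end{theorem}

We also obtain estimates for the heat kernel that hold uniformly up to all strata of the boundary.

\begin{theorem}\label{thm:heat}
Let $H_t$ be the kernel of $e^{-t\Delta}$ with respect to $\mu$. For all $X,Y\in\M_{g,n}$,
\begin{align}
H_t(X,Y)&\le 4\,(1+\sigma^C/t)^{CN}&&\text{for } t>0,\label{eq:heat-upper}\\
|H_t(X,Y)-1|&\le e^{-t/\sigma^C}&&\text{for } t\ge\sigma^C.\label{eq:mixing}
\end{align}
\end{theorem}

In probabilistic terms, Weil--Petersson Brownian motion mixes rapidly. Started at any hyperbolic surface, however special or degenerate, it yields in polynomial time a surface whose law is almost exactly that of a Weil--Petersson random surface in the sense of Mirzakhani \cite{Mi}.

The exponent in \eqref{eq:gap} cannot be taken to be zero.

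\begin{proposition}\label{prop:genus0}
We have $\lambda_1(\M_{0,n})\le Cn^{-1/2}$.
\end{proposition}

Thus the smallest first eigenvalue among the moduli spaces with a given value of $g+n$ lies between two negative powers of $g+n$, once $g+n$ is large. We do not determine the best exponent. For closed surfaces $\lambda_1(\M_{g,0})$ is bounded above (Remark \ref{rem:closed}), and we leave open whether it is also bounded away from zero.

The spectral theory of the Weil--Petersson metric was begun by Ji, Mazzeo, M\"uller and Vasy \cite{JMMV}, who proved essential self-adjointness, discreteness of the spectrum and Weyl's law for functions on $\M_{g,0}$. Gell-Redman and Swoboda \cite{GS} constructed the heat kernel on differential forms in the presence of a single cusp edge, which covers $\M_{1,1}$ and $\M_{0,4}$. These works concern one moduli space at a time. They imply $\lambda_1>0$ by compactness, and we know of no earlier lower bound with a stated dependence on the genus. Comparison geometry does not come close to \eqref{eq:gap}. The Ricci curvature of $\M$ is negative and unbounded below, and the diameter of $\M_{g,0}$ is at least $c\sqrt g$ \cite{CP}. Even on a closed manifold of the same dimension and diameter with Ricci curvature at least $-1$, the Li--Yau bound \cite{LY} is exponentially small in $g$.

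All three theorems are consequences of one estimate for subsolutions of the Poisson equation.

\begin{theorem}\label{thm:torsion}
Let $u\in C_c^\infty(\M)$ be nonnegative and not identically zero, and suppose that $\Delta u\le1$. Then
\begin{equation}\label{eq:torsion}
\max u\le\frac{\sigma^C}{\mu(\supp u)^{-c/N}-1}.
\end{equation}
\end{theorem}

This is a bound for the expected time that Brownian motion takes to leave a set, in terms of the measure of the set alone. The passage from it to the spectral gap is short, and we give it now.

\begin{proof}[Proof of Theorem \ref{thm:gap} using Theorem \ref{thm:torsion}]
Say that $f$ has \emph{finite energy} if it is locally Lipschitz and $f,|\nabla f|\in L^2(\mu)$. Lemma \ref{lem:barriers}(c) below provides $\chi_j\in C_c^\infty(\M)$ with $0\le\chi_j\le1$, $\chi_j\to1$ pointwise and $\int|\nabla\chi_j|^2d\mu\to0$. Truncation and multiplication by $\chi_j$ show that functions of finite energy, constants included, belong to the form domain of $\Delta$. So it suffices to prove \eqref{eq:poincare}.

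We first prove a Faber--Krahn inequality: if $f$ has finite energy and $\mu\{f\ne0\}\le m$, where $0<m<1$, then
\begin{equation}\label{eq:FK}
\int|\nabla f|^2d\mu\ge\sigma^{-C}\,(m^{-c/N}-1)\int f^2d\mu .
\end{equation}
It is enough to prove this for the functions $(\chi_j\min\{|f|,k\}-\delta)_+$, and then to let $\delta\to0$, $j\to\infty$ and $k\to\infty$ in that order. So we may assume that $f$ is Lipschitz, with compact support in an open set $O$ of measure at most $m$. Choose an open set $\Omega$ with smooth boundary such that $\supp f\subset\Omega\Subset O$. Let $w$ solve $\Delta w=1$ in $\Omega$ with $w=0$ on $\p\Omega$; then $w>0$ in $\Omega$.

Given $\delta>0$, choose a smooth convex function $F$ that vanishes near $0$ and satisfies $0\le F'\le1$ and $F(t)\ge t-\delta$. Then $F(w)\in C_c^\infty(\Omega)$ and $\Delta F(w)=F'(w)-F''(w)|\nabla w|^2\le1$. Applying Theorem \ref{thm:torsion} and letting $\delta\to0$, we get $\max w\le\sigma^C/(m^{-c/N}-1)$. Now \eqref{eq:FK} follows from
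\[
\int\frac{f^2}{w}\,d\mu=\int\Big\langle\nabla w,\nabla\frac{f^2}{w}\Big\rangle d\mu
=\int\Big(|\nabla f|^2-\Big|\nabla f-\frac fw\nabla w\Big|^2\Big)d\mu\le\int|\nabla f|^2d\mu .
\]

Finally, let $f$ have finite energy and let $b$ be a median of $f$. Apply \eqref{eq:FK} with $m=1/2$ to $(f-b)_+$ and $(f-b)_-$, and add. Since $2^{c/N}-1\ge (c\log2)/N$ and $N\le3\sigma$, the result is $\int(f-b)^2d\mu\le\sigma^C\int|\nabla f|^2d\mu$. This implies \eqref{eq:poincare}.
\end{proof}

The proof of Theorem \ref{thm:torsion} rests on the complex geometry of $\M$. Let $\omega$ be the Weil--Petersson form. Yau's theorem on $\Mb$ produces a bounded function $\psi\le0$ such that $\omega+dd^c\psi$ is positive and has larger volume form than $\omega$ on $\supp u$. The inequality of the arithmetic and geometric means makes $\psi$ strictly subharmonic there, so that a multiple of $-\psi$ dominates $u$. To bound $-\psi$ we restrict it to a single Teichm\"uller disc, which joins a point where $\psi$ is nearly maximal to a point where $u$ is nearly maximal. On that disc Hadamard's three circles theorem loses a factor $e^{2R}$, where $R$ is the Teichm\"uller distance between the two points, and \emph{the dimension does not appear in the exponent}. By a theorem of Rafi and Tao \cite{RT}, $R=O(\log\sigma)$ on the thick part of $\M$. The crossing cusp edges \eqref{eq:model} are handled separately, by a maximum principle built from geodesic-length functions.

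The idea of controlling a linear equation on a K\"ahler manifold by an auxiliary Monge--Amp\`ere equation and the inequality of the means is taken from the work of Guo, Phong and Sturm \cite{GPS} on Green's functions. It was developed by Guo, Phong, Song and Sturm \cite{GPSS}, who derived Sobolev inequalities from it, and by Guedj and T\^o \cite{GT}. In those papers the Monge--Amp\`ere potential is bounded by an $L^\infty$ estimate of Ko\l odziej's type, whose constants depend on the dimension and on the underlying manifold. Replacing that estimate by one that is polynomial in the dimension, for a volume form as singular as that of \eqref{eq:model}, is the new step here. The deductions of Theorems \ref{thm:cheeger} and \ref{thm:heat} from \eqref{eq:FK} adapt arguments of Buser \cite{Bu} and Grigor'yan \cite{Gr}, and Proposition \ref{prop:genus0} uses the method of Hersch \cite{He} and Bourguignon, Li and Yau \cite{BLY}.

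Other analytic work on a fixed moduli space or cusp edge includes the expansions of the metric by Mazzeo and Swoboda \cite{MS} and Melrose and Zhu \cite{MZ}, quantum ergodicity \cite{BGH}, and index theory \cite{Liu}. For the large genus geometry of $\M$ see \cite{CP,Mi,RT,Wu}. The spectral gap of an individual random hyperbolic surface, studied for instance in \cite{Mi,AM}, is a different quantity from the one considered here.

\tableofcontents

\section{Weil--Petersson differential geometry}\label{sec:geometry}

Let $\T$ be Teichm\"uller space. Functions on $\M$ are identified with mapping class group invariant functions on $\T$, and smoothness always refers to $\T$. Integration by parts and Dirichlet problems can be treated on a finite Galois cover of $\M$ that is a manifold. The Weil--Petersson norm of a tangent vector at $X$ is, up to a fixed factor, the $L^2$ norm of its harmonic Beltrami representative with respect to the hyperbolic area of $X$.

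We write $L=-\Delta$ and $dd^c=2i\p\bar\p$, so that
\[
Lf=\tr_\omega dd^cf,\qquad\text{where}\quad (\tr_\omega\alpha)\,\omega^N=N\,\alpha\wedge\omega^{N-1}.
\]
Let $\sys(X)$ be the length of the shortest closed geodesic of $X$, and put
\[
\T^\eps=\{X\in\T:\sys(X)\ge\eps\},\qquad \M^\eps=\{X\in\M:\sys(X)\ge\eps\}.
\]
The thick part $\M^\eps$ is compact, by Mumford's criterion. Since $\sigma\ge2$ and $N\le3\sigma$, universal constants and powers of $N$ can be absorbed into powers of $\sigma$.

\subsection{Geodesic-length functions and the thin part}

For an essential non-peripheral simple closed curve $\gamma$, let $\ell_\gamma$ be its geodesic-length function on $\T$. By the collar lemma, the primitive closed geodesics of length at most $1$ on a surface are simple and disjoint, so there are at most $N$ of them.

We use two known estimates. The first is
\begin{equation}\label{eq:gradient}
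c\,\ell_\gamma\le|\nabla\ell_\gamma|^2\le C\ell_\gamma\qquad\text{where }\ell_\gamma\le1 .
\end{equation}
It comes from Riera's formula \cite{Ri}; see \cite[Lemma 3.12]{W08}, and \cite{BB} for explicit constants independent of the topology. In particular the function
\begin{equation}\label{eq:rho}
\varrho=\min\{\sys,1\}^{1/2}\quad\text{is Lipschitz, with }|\nabla\varrho|\le C.
\end{equation}
The second is Wolpert's inequality \cite[Corollary 3.4]{W08}
\[
2\ell_\gamma\Hess\ell_\gamma(v,v)\ge d\ell_\gamma(v)^2+3\,d\ell_\gamma(iv)^2\qquad\text{for all tangent vectors }v.
\]
We need only its trace,
\begin{equation}\label{eq:laplace-length}
\ell_\gamma\,L\ell_\gamma\ge2|\nabla\ell_\gamma|^2 .
\end{equation}
The next lemma takes the place of the Hardy inequalities of \cite{JMMV}.

\begin{lemma}\label{lem:barriers}
\begin{enumerate}
\item[(a)] There is a smooth function $W\le0$ on $\M$ with $LW\ge-CN$, such that $\{W\ge-t\}$ is compact for every $t$.
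\item[(b)] For $0<\eps\le1/2$ there is a smooth function $V$ on $\M$ with
\[
-CN\eps\le V\le0,\qquad|\nabla V|\le CN\sqrt\eps,\qquad LV\ge2\cdot\mathbf 1_{\M\setminus\M^\eps}-CN\eps^2 .
\]
\item[(c)] There are $\chi_j\in C_c^\infty(\M)$ with $0\le\chi_j\le1$, $\chi_j\to1$ pointwise and $\int|\nabla\chi_j|^2d\mu\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a smooth function $p\ge0$ on $(0,\infty)$ that vanishes on $[1,\infty)$, put
\[
V_p=-\sum_\gamma\int_{\ell_\gamma}^\infty\frac{p(t)}{t^2}\,dt .
\]
The sum is over isotopy classes of curves. It is locally finite and invariant, and at each point it has at most $N$ nonzero terms. By \eqref{eq:laplace-length},
\begin{equation}\label{eq:LVp}
\begin{split}
LV_p&=\sum_\gamma\Big(\frac{p(\ell_\gamma)}{\ell_\gamma^3}\big(\ell_\gamma L\ell_\gamma-2|\nabla\ell_\gamma|^2\big)+p'(\ell_\gamma)\frac{|\nabla\ell_\gamma|^2}{\ell_\gamma^2}\Big)\\
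&\ge\sum_\gamma p'(\ell_\gamma)\frac{|\nabla\ell_\gamma|^2}{\ell_\gamma^2}.
\end{split}
\end{equation}
Fix a smooth function $\zeta$ with $0\le\zeta\le1$, equal to $1$ on $(0,1/2]$ and to $0$ on $[1,\infty)$.

(a) Take $W=V_\zeta$. It tends to $-\infty$ as $\sys\to0$. Since $\zeta'$ is supported in $[1/2,1]$, the bound on $LW$ follows from \eqref{eq:LVp} and \eqref{eq:gradient}.

(b) Take $V=V_p$ with $p(t)=a\,\zeta(t)\,\eps^2t^2/(\eps^2+t^2)$, where $a$ is a large universal constant. Each term of $V$ has absolute value at most $a\pi\eps/2$. By \eqref{eq:gradient} its gradient is at most $Ca\,\eps^2\ell_\gamma^{1/2}/(\eps^2+\ell_\gamma^2)\le Ca\sqrt\eps$. Moreover
\[
p'(t)=a\,\zeta(t)\frac{2\eps^4t}{(\eps^2+t^2)^2}+a\,\zeta'(t)\frac{\eps^2t^2}{\eps^2+t^2}.
\]
Thus $p'(t)\ge at/2$ on $(0,\eps]$, $p'\ge0$ on $(0,1/2]$, and $p'\ge-Ca\eps^2$ on $[1/2,1]$. If $a$ is large enough, each curve shorter than $\eps$ contributes at least $2$ to the last sum in \eqref{eq:LVp}. Every other curve of length at most $1$ contributes at least $-C\eps^2$.

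(c) Let $\chi_j=\Xi(W/j)$, where $\Xi$ is smooth, equals $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$, and satisfies $0\le\Xi'\le2$. Then
\[
\int|\nabla\chi_j|^2d\mu\le\frac2j\int\langle\nabla\chi_j,\nabla W\rangle\,d\mu=-\frac2j\int\chi_j\,LW\,d\mu\le\frac{CN}{j}.\qedhere
\]
\end{proof}

Fix a small universal constant $\eps_0\le1/2$, below the Margulis constant, and call $\eps$ \emph{admissible} if $0<\eps\le\eps_0/\sigma$. We choose $\eps_0$ so that for admissible $\eps$ the function in Lemma \ref{lem:barriers}(b) satisfies $LV\ge1$ on $\M\setminus\M^\eps$.

\begin{lemma}\label{lem:max}
Let $\eps$ be admissible. If $h$ is smooth and bounded above on $\M$, and $Lh\ge-b$ for a constant $b>0$, then
\[
\sup_\M h\le\max_{\M^\eps}h+CbN\eps .
\]
\end{lemma}

\begin{proof}
For $\delta>0$ the function $h+2bV+\delta W$ attains its maximum, by Lemma \ref{lem:barriers}(a). On $\M\setminus\M^\eps$ we have $L(h+2bV+\delta W)\ge b-CN\delta$, which is positive for small $\delta$. So the maximum is attained in $\M^\eps$. As $V,W\le0$, we get $h+2bV+\delta W\le\max_{\M^\eps}h$ everywhere. Let $\delta\to0$ and use $V\ge-CN\eps$.
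\end{proof}

\subsection{Small balls in the thick part}

Let $B(X,r)$ denote a Weil--Petersson ball in $\T$, and let $v_r$ be the volume of the Euclidean ball of radius $r$ in $\mathbb R^{2N}$. For $0<\eps\le1$ put
\[
r_\eps=c_0\,\eps/N,\qquad \A_rh(X)=\frac1{v_r}\int_{B(X,r)}h\,\dVol,
\]
where $c_0\le1/100$ is a small universal constant. The following lemma says that at scale $r_\eps$ the geometry of $\T^\eps$ is almost Euclidean. It is proved in Appendix \ref{app:mean}.

\begin{lemma}\label{lem:mean}
Let $0<\eps\le1$, $X\in\T^\eps$ and $0<r\le r_\eps$.
\begin{enumerate}
\item[(a)] The exponential map at $X$ is a diffeomorphism from the ball of radius $r$ in $T_X\T$ onto $B(X,r)$, with Jacobian between $1$ and $2$. Moreover $B(X,r)\subset\T^{\eps/2}$.
\item[(b)] If $h\ge0$ is smooth on $\T$ and $Lh\ge-1$, then $h(X)\le\A_rh(X)+r^2$.
\item[(c)] If $h\ge0$ is smooth on $\T$ and $Lh\le N$, then $\A_rh(X)\le2h(X)+r^2$.
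\end{enumerate}
\end{lemma}

\subsection{Teichm\"uller discs}

Let $d_T$ be the Teichm\"uller distance, that is, half the logarithm of the least quasiconformal dilatation. By Teichm\"uller's theorem, for $X,Y\in\T$ there is a holomorphic map $\iota$ from the unit disc to $\T$ with
\begin{equation}\label{eq:disc}
\iota(0)=X,\qquad\iota(\tanh d_T(X,Y))=Y.
\end{equation}
The surface $\iota(z)$ is obtained from $X$ by the Beltrami coefficient $z\bar q/|q|$, for a suitable holomorphic quadratic differential $q$. The tangent vector $\iota'(z)$ is represented by a Beltrami differential of constant modulus $(1-|z|^2)^{-1}$. Harmonic representatives minimize the $L^2$ norm, and the hyperbolic area is at most $4\pi\sigma$. Therefore
\begin{equation}\label{eq:disc-area}
\iota^*\omega\le\frac{4\Lambda}{(1-|z|^2)^2}\,\frac i2\,dz\wedge d\bar z=-\Lambda\,dd^c\log(1-|z|^2),\qquad\text{with }\Lambda=C\sigma .
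\end{equation}

Our information about the large scale geometry of $\M$ is the upper bound in the theorem of Rafi and Tao.

\begin{theorem}[Rafi--Tao \cite{RT}]\label{thm:RT}
There is a universal constant $C$ such that, for all $g$ and $n$ and all $\eps$ below the Margulis constant, the diameter of $\M^\eps$ in the Teichm\"uller metric of $\M$ is at most $C\log(\sigma/\eps)$.
\end{theorem}

In other words, any two points of $\M^\eps$ have lifts to $\T$ at Teichm\"uller distance at most $C\log(\sigma/\eps)$.

\subsection{The K\"ahler class}

The compactification $\Mb$ is a compact complex orbifold. We give it its effective orbifold structure, and functions and forms on it are smooth if they are smooth in orbifold charts.

\begin{lemma}\label{lem:class}
There are a smooth K\"ahler form $\omega_0$ and a continuous function $\varphi$ on $\Mb$ such that $\varphi$ is smooth on $\M$ and the extension of $\omega$ by zero is the current $\omega_0+dd^c\varphi$. Moreover $\int_\M\omega^N=\int_{\Mb}\omega_0^N$.
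\end{lemma}

This goes back to Wolpert \cite{W85}, and we recall a proof for all $(g,n)$ in Appendix \ref{app:class}. The lemma is used only qualitatively: no bound on $\omega_0$ or $\varphi$ enters our estimates.

\section{The Monge--Amp\`ere barrier}\label{sec:barrier}

This section contains the proof of Theorem \ref{thm:torsion}. We first construct the barrier $\psi$. We then show that it cannot be very negative on the whole of a small ball in the thick part, and finally we compare it with $u$.

\subsection{Construction of the barrier}

We use Yau's solution of the Calabi conjecture \cite{Yau}, in its version for orbifolds \cite{Fa}. It states that if $\omega_0$ is a K\"ahler form on a compact connected effective complex orbifold of dimension $N$, and $\Upsilon$ is a smooth positive volume form with $\int\Upsilon=\int\omega_0^N$, then there is a smooth function $\phi$ with $\omega_0+dd^c\phi>0$ and $(\omega_0+dd^c\phi)^N=\Upsilon$.

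\begin{proposition}\label{prop:psi}
Let $K\subset\M$ be compact and let $\mu(K)<m<1$. There is a bounded smooth function $\psi$ on $\M$ with
\[
\sup_\M\psi=0,\qquad\omega+dd^c\psi>0\ \text{ on }\M,\qquad L\psi\ge N(m^{-1/N}-1)\ \text{ on }K .
\]
\end{proposition}

\begin{proof}
Choose $\eta\in C_c^\infty(\M)$ with $0\le\eta\le1$, $\eta=1$ on $K$, and $m':=\int\eta\,d\mu<m$. Then
\[
\Upsilon=\frac\eta m\,\omega^N+\Big(1-\frac{m'}m\Big)\omega_0^N
\]
is a smooth positive volume form on $\Mb$. By Lemma \ref{lem:class} it has the same integral as $\omega_0^N$. Let $\phi$ be given by Yau's theorem, and let $\psi$ be $\phi-\varphi$ minus its supremum. Then $\psi$ is bounded, and on $\M$ it is smooth with $\omega+dd^c\psi=\omega_0+dd^c\phi>0$. Apply the inequality of the arithmetic and geometric means to the eigenvalues of this form with respect to $\omega$. On $K$ it gives
\[
1+\frac{L\psi}N=\frac1N\tr_\omega(\omega+dd^c\psi)\ge\Big(\frac{\Upsilon}{\omega^N}\Big)^{1/N}\ge m^{-1/N}.\qedhere
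\]
\end{proof}

\subsection{Propagation along a Teichm\"uller disc}

\begin{proposition}\label{prop:three}
Let $\psi\le0$ be a smooth function on $\T$ with $\omega+dd^c\psi\ge0$. Let $X,Y\in\T$ satisfy $d_T(X,Y)\le R$, and let $0<\delta\le1$. Then there is a point $Z\in B(X,\delta)$ with
\begin{equation}\label{eq:three}
|\psi(Z)|\le C\,e^{2R}\log(\sigma/\delta)\,\big(|\psi(Y)|+\sigma(R+1)\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\iota$ be the disc in \eqref{eq:disc}, and put $a=\tanh d_T(X,Y)$, so that $1-a\ge e^{-2R}$. By \eqref{eq:disc-area} we can choose $s=c\,\delta/\sqrt\sigma\le1/2$ such that $\iota$ maps $\{|z|\le s\}$ into $B(X,\delta)$. If $a\le s$ we take $Z=Y$. So assume that $a>s$.

By \eqref{eq:disc-area} the function
\[
h(z)=\psi(\iota(z))-\Lambda\log(1-|z|^2)
\]
is subharmonic on the unit disc. Hence $M(t)=\max_{|z|\le t}h(z)$ is a convex function of $\log t$. Put $b=(1+a)/2$. Then $M(a)\ge\psi(Y)$, and since $\psi\le0$,
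\[
M(b)\le\Lambda\log\frac1{1-b}\le\Lambda(2R+1).
\]
We have $\log a=\vartheta\log s+(1-\vartheta)\log b$ with
\[
1>\vartheta=\frac{\log(b/a)}{\log(b/s)}\ge\frac{b-a}{\log(1/s)}\ge\frac{e^{-2R}}{2\log(1/s)} .
\]
Convexity gives $\psi(Y)\le\vartheta M(s)+\Lambda(2R+1)$, and therefore
\[
M(s)\ge-2e^{2R}\log(1/s)\big(|\psi(Y)|+\Lambda(2R+1)\big).
\]
Choose $z$ with $|z|\le s$ and $h(z)=M(s)$, and put $Z=\iota(z)$. Then $0\ge\psi(Z)\ge M(s)-\Lambda$. Since $\log(1/s)\le C\log(\sigma/\delta)$ and $\Lambda=C\sigma$, this proves \eqref{eq:three}.
\end{proof}

The disc may enter the thin part. This causes no difficulty, because \eqref{eq:disc-area} and the hypotheses on $\psi$ hold on all of $\T$.

\subsection{Proof of Theorem \ref{thm:torsion}}

Let $u\in C_c^\infty(\M)$ satisfy $u\ge0$ and $Lu\ge-1$. Fix $m$ with $\mu(\supp u)<m<1$, and put
\[
x=m^{-1/N}>1,\qquad\beta=N(x-1).
\]
Let $\psi$ be given by Proposition \ref{prop:psi} with $K=\supp u$.

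\medskip\noindent\emph{Step 1: comparison.}
The function $\beta u+\psi$ is subharmonic on the relatively compact open set $\{u>0\}$. On the boundary and on the complement of this set it equals $\psi\le0$. The maximum principle gives
\begin{equation}\label{eq:comparison}
0\le\beta u\le-\psi\qquad\text{on }\M .
\end{equation}

\medskip\noindent\emph{Step 2: reduction to the thick part.}
Let $\eps$ be admissible. Taking the trace of $\omega+dd^c\psi>0$ gives $L\psi\ge-N$. Lemma \ref{lem:max}, applied to $u$ and to $\psi$, provides points $X,Y\in\M^\eps$ with
\begin{equation}\label{eq:XY}
\max u\le u(X)+CN\eps,\qquad|\psi(Y)|\le CN^2\eps\le C\sigma .
\end{equation}
By Theorem \ref{thm:RT} they have lifts to $\T$, again denoted $X$ and $Y$, with $d_T(X,Y)\le C\log(\sigma/\eps)$.

\medskip\noindent\emph{Step 3: the value of $u$ at $X$.}
Put $r=r_\eps/4$ and $\delta=r/(2N)$. Proposition \ref{prop:three} and \eqref{eq:XY} give a point $Z\in B(X,\delta)$ with
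\[
|\psi(Z)|\le(\sigma/\eps)^C .
\]
By Lemma \ref{lem:mean}(a), $Z$ lies in $\T^{\eps/2}$. We also have
\[
B(X,r)\subset B(Z,r+\delta),\qquad r+\delta\le r_{\eps/2},\qquad\frac{v_{r+\delta}}{v_r}=\Big(1+\frac1{2N}\Big)^{2N}\le e .
\]
Apply Lemma \ref{lem:mean}(b) to $u$ at $X$, then \eqref{eq:comparison}, and then Lemma \ref{lem:mean}(c) to $-\psi$ at $Z$. This gives
\[
u(X)\le r^2+\A_ru(X)\le r^2+\frac e\beta\,\A_{r+\delta}(-\psi)(Z)\le\eps+\frac e\beta\big(2|\psi(Z)|+1\big).
\]
Together with \eqref{eq:XY} and $\beta\ge x-1$, this shows that there is a universal constant $C_1$ such that
\begin{equation}\label{eq:before-optimizing}
\max u\le C\sigma\eps+\frac{(\sigma/\eps)^{C_1}}{x-1}\qquad\text{for every admissible }\eps .
\end{equation}

\medskip\noindent\emph{Step 4: choice of $\eps$.}
Put $c_1=1/(C_1+1)$ and $\eps=\eps_0\,\sigma^{-1}x^{-c_1}$, which is admissible. Since $x^{C_1c_1}(x^{c_1}-1)\le x-1$, inequality \eqref{eq:before-optimizing} yields
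\[
\max u\le\sigma^C\Big(x^{-c_1}+\frac{x^{C_1c_1}}{x-1}\Big)\le\frac{2\sigma^C}{x^{c_1}-1}=\frac{2\sigma^C}{m^{-c_1/N}-1}.
\]
Letting $m$ decrease to $\mu(\supp u)$ proves \eqref{eq:torsion}. \qed

\medskip

This also completes the proofs of Theorem \ref{thm:gap} and of the Faber--Krahn inequality \eqref{eq:FK}.

\section{Spectral and isoperimetric properties of moduli space}

We now derive the remaining statements of the introduction.

\subsection{The heat kernel and the higher eigenvalues}\label{sec:heat}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
Let $f\in C_c^\infty(\M)$ satisfy $f\ge0$ and $\int f\,d\mu=1$, and put $f_t=e^{-t\Delta}f$. The semigroup preserves positivity and fixes the constants. So $f_t$ is a smooth nonnegative function of finite energy with $\int f_t\,d\mu=1$. Put
\[
I(t)=\int f_t^2\,d\mu,\qquad\tau=I(t)/4,\qquad\nu=c/N,
\]
where $c$ is the constant in \eqref{eq:FK}. The pointwise inequality $f_t^2\le(f_t-\tau)_+^2+2\tau f_t$ gives $\int(f_t-\tau)_+^2d\mu\ge I/2$. Also $\mu\{f_t>\tau\}\le1/\tau$. If $\tau>1$, then \eqref{eq:FK} applied to $(f_t-\tau)_+$ yields
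\[
-I'=2\int|\nabla f_t|^2d\mu\ge\sigma^{-C}(\tau^\nu-1)\,I,
\]
and if $\tau\le1$ this inequality is trivial. Hence $y=\tau^{-\nu}$ satisfies $y'\ge\nu\sigma^{-C}(1-y)$, and so $y(t)\ge1-\exp(-\nu t/\sigma^C)$. Since $(1-e^{-s})^{-1}\le1+1/s$ for $s>0$, we obtain
\[
I(t)\le4\Big(1+\frac{\sigma^C}{\nu t}\Big)^{1/\nu}.
\]
By positivity and density, the right side bounds $\|e^{-t\Delta}\|_{L^1\to L^2}^2$. By self-adjointness it also bounds $\|e^{-2t\Delta}\|_{L^1\to L^\infty}$. The heat kernel is smooth, so this proves \eqref{eq:heat-upper} at every pair of points.

In particular there is a time $t_0\le\sigma^C$ with $\|e^{-t_0\Delta}\|^2_{L^1\to L^2}\le4e$. Let $\Pi$ be the orthogonal projection onto the constants. For $t\ge2t_0$,
\[
e^{-t\Delta}-\Pi=e^{-t_0\Delta}\big(e^{-(t-2t_0)\Delta}-\Pi\big)e^{-t_0\Delta}.
\]
By Theorem \ref{thm:gap} it follows that $\sup|H_t-1|\le4e\cdot\exp(-(t-2t_0)/\sigma^C)$. After increasing $C$ this gives \eqref{eq:mixing}.
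\end{proof}

Since $H_t$ is bounded and $\mu$ is finite, $e^{-t\Delta}$ is compact. This proves the discreteness of the spectrum for all $(g,n)$. To prove \eqref{eq:higher}, take $t=1/\lambda_j$ in \eqref{eq:heat-upper} and use $\sigma^C\lambda_j\ge1$:
\[
\frac je\le\Tr e^{-\Delta/\lambda_j}=\int H_{1/\lambda_j}(X,X)\,d\mu(X)\le4\,(2\sigma^C\lambda_j)^{CN}.
\]
Solving for $\lambda_j$ gives \eqref{eq:higher}.

\subsection{The isoperimetric inequality}\label{sec:iso}

Buser's inequality \cite{Bu} does not apply directly, because the Ricci curvature is unbounded below. We smooth the indicator function of $E$ in the thick part only, and we show that little of $E$ lies elsewhere.

\begin{proof}[Proof of Theorem \ref{thm:cheeger}]
Put $m=\mu(E)$ and $P=\Area(\p E)/\Vol(\M)$. Passing to the complement if necessary, we assume that $0<m\le1/2$. We must show that $P\ge\sigma^{-C}m$, so we may also assume that $P\le m$. Let $\eps=\sigma^{-C_2}$, where $C_2$ is a large universal constant to be chosen.

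\medskip\noindent\emph{Step 1: the thin part of $E$.}
Let $V$ and $\chi_j$ be as in Lemma \ref{lem:barriers}. The divergence theorem for the vector field $\chi_j\nabla V$ gives
\[
\int_E\chi_j\,LV\,d\mu\le\sup|\nabla V|\,\Big(P+\int|\nabla\chi_j|\,d\mu\Big).
\]
Inserting the bounds for $LV$ and $|\nabla V|$ and letting $j\to\infty$, we find
\begin{equation}\label{eq:thinE}
\mu(E\setminus\M^\eps)\le CN\big(\sqrt\eps\,P+\eps^2m\big).
\end{equation}
If $C_2$ is large, the right side is at most $m/4$.

\medskip\noindent\emph{Step 2: smoothing.}
Let $U=\{\sys>\eps/4\}\subset\M$ and $r=r_{\eps/4}/2$. Let $\widetilde E\subset\T$ be the preimage of $E$, and define a function on $U$ by
\[
f(X)=\frac{\Vol(\widetilde E\cap B(X,r))}{\Vol(B(X,r))}.
\]
By Lemma \ref{lem:mean}(a) the denominator is at least $v_r$. By the same lemma, moving $X$ a distance $\delta<r$ changes the numerator and the denominator by at most $2(v_{r+\delta}-v_{r-\delta})$. Hence $f$ is locally Lipschitz, with $|\nabla f|\le CN/r$.

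Again by Lemma \ref{lem:mean}(a), $|f(X)-\mathbf 1_E(X)|$ is at most twice the proportion of unit vectors at $X$ whose geodesic meets $\p E$ within time $r$. Every such vector is obtained by flowing a unit vector based on $\p E$ backwards for a time in $[0,r]$. The geodesic flow preserves Liouville measure, so the Jacobian of this parametrization is the absolute cosine of the angle with the normal of $\p E$, which is at most $1$. Therefore
\[
\int_U|f-\mathbf 1_E|\,d\mu\le2rP .
\]
It follows that the set $G=\{X\in U:|f(X)-\mathbf 1_E(X)|\ge1/4\}$ satisfies
\begin{equation}\label{eq:G}
\mu(G)\le8rP\le m/10 .
\end{equation}

\medskip\noindent\emph{Step 3: a test function.}
With $\varrho$ as in \eqref{eq:rho}, put
\[
F=\min\{1,(2f-\tfrac12)_+\},\qquad\eta=\min\{1,(2\varrho/\sqrt\eps-1)_+\}.
\]
On $U\setminus G$ we have $F=\mathbf 1_E$ and $\nabla F=0$. The function $\eta$ vanishes outside $U$, equals $1$ on $\M^\eps$, and satisfies $|\nabla\eta|^2\le C/\eps$. So $h=\eta F$, extended by zero, is Lipschitz with compact support. It vanishes outside $E\cup G$ and equals $1$ on $(E\cap\M^\eps)\setminus G$. By \eqref{eq:thinE} and \eqref{eq:G},
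\[
\mu\{h\ne0\}\le2/3,\qquad\int h^2d\mu\ge m/2 .
\]
Thus \eqref{eq:FK} gives $\int|\nabla h|^2d\mu\ge\sigma^{-C_3}m$, where $C_3$ is universal and does not depend on $C_2$. In the other direction, \eqref{eq:thinE} and \eqref{eq:G} give
\[
\int|\nabla h|^2d\mu\le\frac{CN^2}{r^2}\,\mu(G)+\frac C\eps\big(\mu(G)+\mu(E\setminus\M^\eps)\big)\le(\sigma/\eps)^CP+CN\eps\,m .
\]
Choose $C_2$ so large that $CN\eps\le\sigma^{-C_3}/2$. The last term is then absorbed, and we conclude that $P\ge\sigma^{-C}m$.
\end{proof}

\subsection{Upper bounds}

\begin{proof}[Proof of Proposition \ref{prop:genus0}]
Let $\Phi\colon\Mb_{0,n}\to\Mb_{0,4}\cong\mathbb P^1$ be the holomorphic map that forgets all but the first four points. Identify $\mathbb P^1$ with the unit sphere in $\mathbb R^3$, with area form $\alpha$. The measure $\Phi_*\mu$ has no atoms. By Hersch's lemma \cite{He}, after composing with a M\"obius transformation we may assume that the three coordinates $\Phi_1,\Phi_2,\Phi_3$ have mean zero. They satisfy $\sum\Phi_i^2=1$ and $\sum|\nabla\Phi_i|^2=2\tr_\omega\Phi^*\alpha$. Hence
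\[
\lambda_1\le\frac{2N\int_\M\Phi^*\alpha\wedge\omega^{N-1}}{\int_\M\omega^N}.
\]
Since $\omega$ has continuous potentials (Lemma \ref{lem:class}), both integrals are intersection numbers on $\Mb_{0,n}$. In particular the $\Phi_i$ have finite energy, which justifies their use as test functions.

The class of $\Phi^*\alpha$ is $4\pi$ times that of a fiber. The fiber over a boundary point of $\Mb_{0,4}$ is the reduced union of the boundary divisors that separate $\{1,2\}$ from $\{3,4\}$. For each $0\le k\le n-4$, there are $\binom{n-4}k$ of these divisors with $k$ further points on the side of $\{1,2\}$, and each is a copy of $\Mb_{0,k+3}\times\Mb_{0,n-1-k}$. The class of $\omega$ is a fixed multiple of $\kappa_1$, and it restricts on each such divisor to the sum of the Weil--Petersson classes of the factors \cite{W83,AC}. Writing $\mathsf V_j=\Vol(\M_{0,j})$, with $\mathsf V_3=1$, we obtain
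\[
\lambda_1\le\frac{8\pi}{\mathsf V_n}\sum_{k=0}^{n-4}\binom{n-4}k\,\mathsf V_{k+3}\,\mathsf V_{n-1-k}.
\]
By \cite{MaZo} there is a constant $a>0$ such that $\mathsf V_j$ is comparable to $j!\,j^{-7/2}a^j$, uniformly in $j\ge3$. Thus $\mathsf V_{k+3}/k!\le C(k+1)^{-1/2}a^k$ and $\mathsf V_n/(n-4)!\ge c\,n^{1/2}a^{n-4}$. Therefore
\[
\lambda_1\le Cn^{-1/2}\sum_{k=0}^{n-4}(k+1)^{-1/2}(n-3-k)^{-1/2}\le Cn^{-1/2}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:closed}
For closed surfaces, Mirzakhani \cite[Theorem 4.2]{Mi} showed that $c\eps^2\le\mu\{\sys<\eps\}\le C\eps^2$ for small $\eps$ and large $g$. So the variance of the function $\varrho$ in \eqref{eq:rho} is bounded below as $g\to\infty$, while its gradient is bounded above. Hence $\lambda_1(\M_{g,0})\le C$.
\end{remark}

\appendix

\section{Potentials for the Weil--Petersson form}\label{app:class}

We prove Lemma \ref{lem:class}. The facts from pluripotential theory that we use can be found in \cite[Chapters I and III]{De}.

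Near a point of $\Mb$ take an orbifold chart $(t_1,\dots,t_k,s)$ in which $\M$ is given by $t_1\cdots t_k\ne0$. The function
\[
\rho=\sum_{j=1}^k\frac1{\log(1/|t_j|)}+|s|^2
\]
is continuous and plurisubharmonic near the origin, and $dd^c\rho$ dominates a smooth positive form there. Masur's estimate \cite{Ma} (see \cite[Theorem 2]{MZ} for all $g$ and $n$) is the statement \eqref{eq:model}. In this chart it reads
\[
b^{-1}dd^c\rho\le\omega\le b\,dd^c\rho\qquad\text{where }t_1\cdots t_k\ne0,
\]
with a constant $b$ that depends on the chart.

In particular $\omega$ has locally finite mass. By the Skoda--El Mir theorem its extension by zero is a closed positive current, which we still call $\omega$. The current $b\,dd^c\rho-\omega$ is closed and positive too. So locally there are plurisubharmonic functions $\phi_1,\phi_2$ with $dd^c\phi_1=\omega$ and $\phi_1+\phi_2=b\rho$. Both are upper semicontinuous and their sum is continuous, so $\phi_1$ is continuous. Averaging makes it invariant under the finite group of the chart.

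Any two such local potentials differ by a pluriharmonic function. Patching them with a partition of unity, we get $\omega=\omega_1+dd^c\varphi_1$, where $\omega_1$ is a smooth closed form and $\varphi_1$ is continuous on $\Mb$. The current $\omega$ dominates a smooth positive form. Richberg's regularization theorem therefore gives a smooth function $\varphi_2$ such that $\omega_0=\omega_1+dd^c\varphi_2$ is K\"ahler. Its proof uses only convolution in charts and regularized maxima, so it applies to orbifolds. Put $\varphi=\varphi_1-\varphi_2$. This function is smooth on $\M$ by elliptic regularity.

Finally, since $\varphi$ is bounded, the Bedford--Taylor products $(\omega_0+dd^c\varphi)^j$ are cohomologous to $\omega_0^j$ and put no mass on the boundary divisor. The case $j=N$ gives $\int_\M\omega^N=\int_{\Mb}\omega_0^N$. \qed

\section{Mean value inequalities}\label{app:mean}

We prove Lemma \ref{lem:mean}, beginning with a crude bound for the curvature.

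Let $X\in\T^\eps$ with $\eps\le1$, and let $\xi$ be a harmonic Beltrami differential on $X$. We claim that
\begin{equation}\label{eq:sup}
\|\xi\|_\infty\le C\eps^{-1}\|\xi\|_2 .
\end{equation}
Outside the cusp neighborhoods bounded by horocycles of length $1$, the injectivity radius of $X$ is at least $c\eps$. There \eqref{eq:sup} is the mean value inequality for a holomorphic quadratic differential on an embedded disc. In a cusp neighborhood $\{0<|z|\le e^{-2\pi}\}$ we have $|\xi|=|F(z)|\,|z|\log^2|z|$ with $F$ holomorphic at $0$. The factor $|z|\log^2|z|$ increases with $|z|$ in this range, so $|\xi|$ is largest on the bounding horocycle. This proves \eqref{eq:sup}.

By the Tromba--Wolpert formula \cite{Tr,W86}, the curvature tensor evaluated on $\xi_1,\bar\xi_2,\xi_3,\bar\xi_4$ is a fixed multiple of
\[
\int_XD(\xi_1\bar\xi_2)\,\xi_3\bar\xi_4\,dA+\int_XD(\xi_1\bar\xi_4)\,\xi_3\bar\xi_2\,dA,\qquad D=2(\Delta_X+2)^{-1},
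\]
where $\Delta_X\ge0$ is the Laplacian of the surface. The operator $D$ has norm at most $1$ on $L^2(X)$, and the sectional curvatures are negative \cite{Tr,W86}. By \eqref{eq:sup}, the sectional curvatures on $\T^{\eps/2}$ therefore lie in $[-\kappa^2,0]$, with $\kappa=C/\eps$.

\begin{proof}[Proof of Lemma \ref{lem:mean}]
(a) By \eqref{eq:rho}, if $c_0$ is small then every path of length at most $r_\eps$ from $X$ stays in $\T^{\eps/2}$. Since $\M^{\eps/2}$ is compact, all geodesics from $X$ exist up to this length. By Wolpert's theorem \cite{W87}, any two points of $\T$ are joined by a unique geodesic, and $\exp_X$ is a diffeomorphism from its domain onto $\T$. Let $J(t,\theta)$ be its Jacobian at $t\theta$, where $\theta$ is a unit vector. Comparison of Jacobi fields gives, for $0<t\le r_\eps$ and small $c_0$,
\begin{equation}\label{eq:jacobian}
0\le\p_t\log J\le(2N-1)\Big(\kappa\coth\kappa t-\frac1t\Big)\le2N\kappa\le\frac1{2r_\eps}.
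\end{equation}
Hence $1\le J\le e^{1/2}<2$.

(b), (c) Let $d\theta$ be the uniform probability measure on the unit sphere of $T_X\T$, and put
\[
S(t)=\int h(\exp_Xt\theta)\,J(t,\theta)\,d\theta .
\]
Then $S(0)=h(X)$, and $\A_rh(X)$ is the average of $S$ over $[0,r]$ with respect to the probability measure $2Nr^{-2N}t^{2N-1}dt$. The divergence theorem gives
\[
S'(t)=\frac t{2N}\,\A_t(Lh)(X)+\int h(\exp_Xt\theta)\,\p_tJ(t,\theta)\,d\theta .
\]
Since $h\ge0$, \eqref{eq:jacobian} shows that the last integral lies between $0$ and $S(t)/(2r_\eps)$. If $Lh\ge-1$, then $S'(t)\ge-t$, so $S(t)\ge h(X)-t^2/2$. This proves (b). If $Lh\le N$, then $S'(t)\le t+S(t)/(2r_\eps)$, so $S(t)\le e^{1/2}(h(X)+t^2/2)$. This proves (c).
\end{proof}

\end{document}
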